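# Conical, convex and consistent bicombings: a solution of the Descombes–Lang problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Descombes and Lang asked whether a metric space with a conical geodesic bicombing admits a convex one, and whether a space with a convex bicombing admits a consistent convex one. We prove that every proper metric space with a conical bicombing admits a consistent convex bicombing, by an equivariant construction. We also prove that every injective metric space admits a consistent convex bicombing. For general complete spaces we show that both questions have negative answers. The main tool is the random-walk iteration of midpoint inequalities from the Polymath theorem on homogeneous length functions, run along a self-similar schedule of step sizes.

## 1. Introduction

All geodesics are parametrized on $[0,1]$ with constant speed. A *bicombing* $\sigma$ on a metric space $X$ chooses a geodesic $\sigma_{xy}$ from $x$ to $y$ for each $x,y\in X$. It is

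- *conical* if $d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y')$ always holds;
- *convex* if every function $t\mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))$ is convex;
- *consistent* if $\sigma_{pq}(t)=\sigma_{xy}((1-t)a+tb)$ whenever $a\le b$, $p=\sigma_{xy}(a)$ and $q=\sigma_{xy}(b)$;
- *reversible* if $\sigma_{xy}(t)=\sigma_{yx}(1-t)$;
- *equivariant* under an isometry $g$ if $g\circ\sigma_{xy}=\sigma_{gx,gy}$.

Descombes and Lang [DL] organized the metric notions of nonpositive curvature into a hierarchy. After CAT(0) spaces and Busemann spaces come the following three conditions, for which we keep their labels.

- **(C)** $X$ admits a consistent convex bicombing.
- **(D)** $X$ admits a convex bicombing.
- **(E)** $X$ admits a conical bicombing.

Clearly (C) ⇒ (D) ⇒ (E). Condition (E) is often easy to obtain: it passes to 1-Lipschitz retracts and holds in every injective metric space. Condition (C) is the usual hypothesis for extending CAT(0) theory. Descombes and Lang asked whether (E) ⇒ (D) and whether (D) ⇒ (C).

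### Previous results

Descombes and Lang proved (E) ⇒ (D) for proper spaces, and (D) ⇒ (C) for spaces whose bounded subsets have finite combinatorial dimension [DL, Theorems 1.1 and 1.2]. The latter hypothesis is restrictive; it fails even for the Euclidean plane.

Basso and Miesch constructed a convex bicombing that is not consistent, on a space that nevertheless satisfies (C). They asked whether (D) ⇒ (C) for proper spaces [BM, Question 1.2].

The strongest general result that we know of is due to Basso [Bas, Theorem 1.4]. A proper space satisfying (E) has a consistent bicombing $\gamma$ along whose geodesics the distance to each point is convex, and for which $t\mapsto d(\gamma_{xy}(t),\gamma_{x'y'}(t))$ is convex *provided that* $d(x,y)=d(x',y')$. That bicombing is not known to be conical. The implication (E) ⇒ (C) is stated as open in [Bas] and in [BKS, Question 7.1].

### New results

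**Theorem 1.** *Let $X$ be a proper metric space with a conical bicombing $\sigma$. Then $X$ admits a reversible, consistent, convex bicombing. It can be chosen equivariant under all isometries under which $\sigma$ is equivariant.*

*If $X$ is only assumed complete, the same conclusion holds for its ultrapower $X^\omega$.*

**Theorem 2.** *Every injective metric space, proper or not, admits a reversible, consistent, convex bicombing.*

**Theorem 3.** *There are bounded, separable, complete metric spaces $X_1$ and $X_2$ such that*

1. *$X_1$ admits a reversible conical bicombing but no convex bicombing;*
2. *$X_2$ admits a reversible convex bicombing but no consistent conical bicombing.*

Thus (C), (D) and (E) are equivalent for proper spaces, all hold for injective spaces, and are pairwise distinct for complete spaces. Theorem 2 makes no claim of equivariance. For group actions, Theorem 1 gives the following.

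**Corollary 4.** *(a) Every proper injective metric space has a reversible, consistent, convex bicombing that is equivariant under its full isometry group.*

*(b) If a group acts metrically properly and coboundedly by isometries on an injective space, then it acts in the same way on a complete space with an equivariant, reversible, consistent, convex bicombing. This applies to all hierarchically hyperbolic groups, in particular to mapping class groups of finite-type surfaces.*

The space in (b) need not be proper.

### The method

The proof that homogeneous length functions vanish on commutators [Pol] derives a midpoint inequality
$$f(m,k)\le\tfrac12\big(f(m-1,k)+f(m+1,k-1)\big)$$
for a two-parameter family of lengths. It then iterates this inequality with independent random signs. The unwanted displacement is controlled by its second moment, which is far smaller than the triangle inequality would suggest.

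We apply this idea to $f(s,t)=d(u(s),v(t))$, where $u$ and $v$ are geodesics built by repeatedly taking midpoints. If both are built with a single step size, the walk can move diagonally only with slope $\pm1$. Consistency requires all slopes.

We therefore use many step sizes, each contributing the same variance, in an order that is almost invariant under every rational rescaling. Two walks can then be coupled along any rational slope, and the unmatched steps carry a vanishing fraction of the variance.

The counterexamples use a second-moment estimate in the opposite direction. In a suitable complete space, the variance cannot escape to arbitrarily small scales. Theorem 2 combines a synchronized splitting argument with a fixed point theorem.

## 2. Preliminaries

A *midpoint map* on $X$ will mean a map $m\colon X\times X\to X$ satisfying $m(x,x)=x$, $m(x,y)=m(y,x)$ and
$$d(m(x,y),m(x',y'))\le\tfrac12 d(x,x')+\tfrac12 d(y,y').\tag{2.1}$$
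Then $m(x,y)$ is a metric midpoint of $x$ and $y$. In particular, a complete space with a midpoint map is geodesic.

**Lemma 2.1** ([BM, proof of Proposition 1.3]). *A complete space with a conical bicombing $\sigma$ has a midpoint map that commutes with all isometries under which $\sigma$ is equivariant.*

*Proof.* Put $x_0=x$, $y_0=y$, $x_{k+1}=\sigma_{x_ky_k}(\frac12)$ and $y_{k+1}=\sigma_{y_kx_k}(\frac12)$. Then $d(x_{k+1},x_k)=\frac12d(x_k,y_k)$ and
$$d(x_{k+1},y_{k+1})\le\tfrac12d(x_k,y_{k+1})+\tfrac12d(y_k,y_{k+1})=\tfrac12d(x_k,y_k).$$
So both sequences converge to a common point $m(x,y)$. The construction is symmetric and equivariant. By induction, $(x,y)\mapsto x_k$ and $(x,y)\mapsto y_k$ satisfy (2.1) for $k\ge1$. ∎

Call geodesics $u,v$ *compatible* if $(s,t)\mapsto d(u(s),v(t))$ is convex on $[0,1]^2$. Every geodesic is compatible with itself.

**Lemma 2.2.** *A bicombing $\gamma$ whose geodesics are pairwise compatible is convex, consistent and reversible.*

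*Proof.* Convexity is immediate. For arbitrary $a,b\in[0,1]$, put $p=\gamma_{xy}(a)$ and $q=\gamma_{xy}(b)$. The function
$$t\mapsto d\big(\gamma_{xy}((1-t)a+tb),\gamma_{pq}(t)\big)$$
is convex, nonnegative and zero at both ends. It therefore vanishes. This gives consistency, and the case $(a,b)=(1,0)$ gives reversibility. ∎

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N=\{1,2,\dots\}$. The *ultrapower* $X^\omega$ is the set of bounded sequences in $X$, with distance $\lim_\omega d(x_n,y_n)$, modulo distance zero. It is complete, and isometries of $X$ act on it coordinatewise. The constant sequences form an isometric copy of $X$, which is all of $X^\omega$ when $X$ is proper.

A sequence of conical bicombings $\sigma^n$ on $X$ has a *limit* on $X^\omega$. This is the conical bicombing given by
$$\big((x_n),(y_n),t\big)\mapsto\big(\sigma^n_{x_ny_n}(t)\big).$$

## 3. Proof of Theorem 1

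In this section $X$ is a complete space with a midpoint map $m$.

### 3.1. A bicombing for each sequence of step sizes

For $h\ge0$, put $\bar h(t)=\min(h,t,1-t)$. For a curve $u\colon[0,1]\to X$, define
$$T_hu(t)=m\big(u(t-\bar h(t)),\,u(t+\bar h(t))\big).$$
Note that $T_0$ is the identity. For a nonempty finite sequence $W=(h_1,\dots,h_p)$ of positive numbers, put $R_W=T_{h_1}\cdots T_{h_p}$.

**Lemma 3.1.** *For all $x,y\in X$ there is a unique geodesic $\sigma^W_{xy}$ from $x$ to $y$ fixed by $R_W$. These geodesics form a reversible conical bicombing, equivariant under all isometries commuting with $m$.*

*Proof.* The two maps $t\mapsto t\pm\bar h(t)$ are nondecreasing, fix $0$ and $1$, and have average $t$. By (2.1), $T_h$ preserves endpoints and does not increase Lipschitz constants. Hence it maps geodesics from $x$ to $y$ to geodesics from $x$ to $y$.

Write $R=R_W$ and extend $(h_i)$ periodically. Fix $t$, take independent uniform signs $Y_i$, and set
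$$S_0=t,\qquad S_i=S_{i-1}+Y_i\,\bar h_i(S_{i-1}).$$
Iterating (2.1) gives, for all curves $u,v$,
$$d(R^ku(t),R^kv(t))\le\mathbf E\,d\big(u(S_{kp}),v(S_{kp})\big).\tag{3.1}$$
The bounded martingale $(S_i)$ converges almost surely. Its increments tend to zero, so its limit lies in $\{0,1\}$. The limit is $1$ with probability $t$.

If $u,v$ are geodesics from $x$ to $y$, the right side of (3.1) is at most
$$2d(x,y)\,\mathbf E\min(S_{kp},1-S_{kp}).$$
This bound is independent of $u,v$ and tends to zero. Taking $v=R^ju$ shows that $R^ku$ converges pointwise to a geodesic. The limit is fixed by $R$, because $Ru(t)$ depends continuously on finitely many values of $u$. The same bound gives uniqueness, and uniqueness gives reversibility and equivariance.

Finally, apply (3.1) to $u=\sigma^W_{xy}$ and $v=\sigma^W_{x'y'}$, and let $k\to\infty$. This is the conical inequality. ∎

### 3.2. A self-similar schedule

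For a nonempty finite set $Q\subset\mathbb N$ and $N\in\mathbb N$, let
$$\mathcal E(Q,N)=\{(k/q^2,\,q):q\in Q,\ k\in\mathbb N,\ k\le Nq^2\}.$$
We call $(\tau,q)$ an *event* with *time* $\tau$ and *label* $q$. Order the events by time, breaking ties by label.

For $\varepsilon>0$, let $W(Q,\varepsilon)$ be obtained by listing $\mathcal E(Q,1)$ in order and replacing each event with label $q$ by the step size $\varepsilon/q$. The step $\varepsilon/q$ occurs $q^2$ times, so every label contributes the same variance $\varepsilon^2$.

**Lemma 3.2.** *For $a\in\mathbb N$, the sequence $W(aQ,a\varepsilon)$ is the concatenation of $a^2$ copies of $W(Q,\varepsilon)$.*

*Proof.* The map $(\tau,q)\mapsto(\tau/a^2,aq)$ is an order-preserving bijection from $\mathcal E(Q,a^2)$ onto $\mathcal E(aQ,1)$. It preserves step sizes, since $a\varepsilon/(aq)=\varepsilon/q$. The set $\mathcal E(Q,a^2)$ consists of $a^2$ successive time translates of $\mathcal E(Q,1)$. ∎

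Take independent uniform signs $Y_{q,k}$, one for each event $(k/q^2,q)$, and put
$$\zeta_q=\frac1q\sum_{k=1}^{q^2}Y_{q,k}.$$
The variables $\zeta_q$ are independent, with mean $0$ and variance $1$.

**Lemma 3.3** (splitting inequality). *Let $u,v$ be geodesics of the bicombing $\sigma^{W(Q,\varepsilon)}$, and let $f(s,t)=d(u(s),v(t))$. For nonzero integers $a,b$, put*
$$\xi=\Big(a\varepsilon\sum_{q\in|a|Q}\zeta_q,\ \ b\varepsilon\sum_{q\in|b|Q}\zeta_q\Big),\qquad r=\max(a^2,b^2)\,\varepsilon\sum_{q\in Q}q .$$
*Then $\|\xi\|_\infty\le r$, and*
$$f(z)\le\mathbf E f(z+\xi)\qquad\text{for all }z\in[r,1-r]^2.\tag{3.2}$$

*Proof.* List $\mathcal E(|a|Q\cup|b|Q,1)$ in order, and let $q_1,\dots,q_N$ be the labels. Put
$$\alpha_i=\frac{a\varepsilon}{q_i}\,\mathbf 1_{|a|Q}(q_i),\qquad \beta_i=\frac{b\varepsilon}{q_i}\,\mathbf 1_{|b|Q}(q_i).$$
Then $\sum_i|\alpha_i|=a^2\varepsilon\sum_{q\in Q}q\le r$, and likewise $\sum_i|\beta_i|\le r$. Moreover $\xi=\sum_iY_i(\alpha_i,\beta_i)$, where $Y_i$ is the sign of the $i$-th event.

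For $0\le i\le N$, define
$$u_i=T_{|\alpha_{i+1}|}\cdots T_{|\alpha_N|}u,\qquad v_i=T_{|\beta_{i+1}|}\cdots T_{|\beta_N|}v,\qquad f_i(s,t)=d(u_i(s),v_i(t)).$$
The nonzero terms of $(|\alpha_i|)$ form the sequence $W(|a|Q,|a|\varepsilon)$. By Lemma 3.2,
$$u_0=R_{W(Q,\varepsilon)}^{\,a^2}u=u.$$
Similarly $v_0=v$. Hence $f_0=f_N=f$.

By (2.1) and the symmetry of $m$,
$$f_{i-1}(z)\le\tfrac12f_i\big(z+(\alpha_i,\beta_i)\big)+\tfrac12f_i\big(z-(\alpha_i,\beta_i)\big)$$
whenever both points on the right lie in $[0,1]^2$. A walk with these steps that starts in $[r,1-r]^2$ never leaves $[0,1]^2$. Iterating the inequality gives (3.2). ∎

The vector $\xi=(\xi_1,\xi_2)$ has mean zero, and
$$\mathbf E\xi_1^2=a^2\varepsilon^2\,\#Q,\qquad \mathbf E\xi_2^2=b^2\varepsilon^2\,\#Q,\qquad \mathbf E\xi_1\xi_2=ab\,\varepsilon^2\,\#(|a|Q\cap|b|Q).\tag{3.3}$$

### 3.3. Passing to the limit

*Proof of Theorem 1.* Proper spaces are complete and equal to their ultrapowers, so it suffices to prove the second assertion. Let $m$ be given by Lemma 2.1.

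Let $p_1,p_2,\dots$ be the primes. We use the standard multiplicative Følner sets, and put
$$Q_n=\{p_1^{e_1}\cdots p_n^{e_n}:0\le e_i<n\},\qquad \varepsilon_n=\Big(n\sum_{q\in Q_n}q\Big)^{-1}.$$
Let $\gamma$ be the limit on $X^\omega$ of the bicombings $\sigma^n=\sigma^{W(Q_n,\varepsilon_n)}$. It has the required equivariance. By Lemma 2.2, it remains to show that
$$f(s,t)=d(\gamma_{xy}(s),\gamma_{x'y'}(t))$$
is convex for all $x,y,x',y'\in X^\omega$.

Choose representing sequences, and put $f_n(s,t)=d(\sigma^n_{x_ny_n}(s),\sigma^n_{x'_ny'_n}(t))$. These functions are uniformly bounded and uniformly Lipschitz. They therefore converge to $f$ uniformly along $\omega$.

Fix nonzero integers $a,b$. Writing $\nu_p$ for the $p$-adic valuation, we have for large $n$
$$\theta_n:=\frac{\#(|a|Q_n\cap|b|Q_n)}{\#Q_n}=\prod_{p\mid ab}\Big(1-\frac{|\nu_p(a)-\nu_p(b)|}{n}\Big).$$
Thus $\theta_n\to1$. Let $\xi^{(n)}$ be the vector of Lemma 3.3 for $(Q_n,\varepsilon_n)$. The corresponding value of $r$ is $r_n=\max(a^2,b^2)/n$.

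Let $\varphi\ge0$ be a smooth function on $\mathbb R^2$ with compact support in $(0,1)^2$. For large $n$ this support lies in $[r_n,1-r_n]^2$. Multiply (3.2) by $\varphi$, integrate, and change variables to obtain
$$\int_{[0,1]^2}f_n(z)\,\big(\mathbf E\varphi(z-\xi^{(n)})-\varphi(z)\big)\,dz\ge0.\tag{3.4}$$

By (3.3),
$$\mathbf E\|\xi^{(n)}\|_\infty^3\le r_n(a^2+b^2)\,\varepsilon_n^2\,\#Q_n.$$
Taylor's formula and (3.3) now give, uniformly in $z$,
$$\mathbf E\varphi(z-\xi^{(n)})-\varphi(z)=\frac{\varepsilon_n^2\,\#Q_n}{2}\Big(a^2\varphi_{ss}(z)+2ab\,\theta_n\varphi_{st}(z)+b^2\varphi_{tt}(z)+O(1/n)\Big).$$
Divide (3.4) by $\varepsilon_n^2\,\#Q_n/2$ and take the limit along $\omega$. This yields
$$\int f\cdot(a\partial_s+b\partial_t)^2\varphi\ge0.$$

By homogeneity and continuity, this inequality holds for all real $a,b$. Hence every mollification of $f$ has positive semidefinite Hessian on the smaller square where it is defined. Since $f$ is continuous, it is convex on $[0,1]^2$. ∎

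*Proof of Corollary 4.* An injective space $X$ is complete and has a conical bicombing equivariant under all isometries [Lan, Proposition 3.8]. So (a) follows from Theorem 1.

For (b), let $G$ act metrically properly and coboundedly on $X$, and fix $o\in X$. The action on $X^\omega$ is metrically proper, since the orbit of $o$ is unchanged.

Suppose that every point of $X$ is within distance $D$ of $Go$. Given a bounded sequence $(x_n)$, choose $g_n$ with $d(x_n,g_no)\le D$. By metric properness only finitely many elements $g_n$ occur, so $g_n$ is constant on a set belonging to $\omega$. Thus every point of $X^\omega$ is within distance $D$ of $Go$. Theorem 1 supplies the bicombing on $X^\omega$.

Hierarchically hyperbolic groups act metrically properly and coboundedly on injective spaces by [HHP]. ∎

## 4. Proof of Theorem 2

We use two classical facts.

- A metric space is injective if and only if it is *hyperconvex*: any family of closed balls $B(x_i,r_i)$ with $r_i+r_j\ge d(x_i,x_j)$ for all $i,j$ has a common point [AP].
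- Every 1-Lipschitz self-map of a nonempty bounded hyperconvex space has a fixed point ([Sin], [Soa]; see also [Bai]).

Let $X$ be injective. By Zorn's lemma, there is a maximal family $\mathcal F$ of pairwise compatible geodesics that contains all constant geodesics. Fix $x,y\in X$. We will construct a geodesic from $x$ to $y$ compatible with every member of $\mathcal F$. By maximality it belongs to $\mathcal F$, and Lemma 2.2 then proves the theorem.

**Step 1: a fixed point.** A *segment* is a map $c\colon[0,1]\to[0,1]\times X$ of the form
$$c(r)=\big(\alpha(r),\eta(\beta(r))\big),$$
where $\eta\in\mathcal F$ and $\alpha,\beta\colon[0,1]\to[0,1]$ are affine. Constant maps are segments, and so are affinely reparametrized restrictions of segments.

Put $D=d(x,y)$ and
$$L(t,w)=\max\{d(x,w)-tD,\ d(y,w)-(1-t)D\},$$
$$U(t,w)=\min\{d(x,w)+tD,\ d(y,w)+(1-t)D\}.$$
Then $0\le U-L\le2D$. The function $L$ is convex along segments, because $\mathcal F$ contains the constants.

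Let $\mathcal K$ be the set of all functions $f$ on $[0,1]\times X$ with $L\le f\le U$, with the supremum metric. As a product of compact intervals of bounded length, it is bounded and hyperconvex. For $f\in\mathcal K$ define
$$f^*(t,w)=\sup_{w'\in X}\big(d(w,w')-f(t,w')\big),$$
$$\Lambda f(z)=\inf\{(1-r)f(c(0))+rf(c(1)):\ c\text{ a segment},\ r\in[0,1],\ c(r)=z\}.$$
The first operation comes from the Isbell–Dress description of the injective hull (see [Lan]). The second is the lamination step familiar from the calculus of variations.

Both operations preserve $\mathcal K$:

- The bound $f\ge L$ and the triangle inequality give $f^*\le U$.
- The bound $f\le U$, used at $w'=x$ and $w'=y$, gives $f^*\ge L$.
- We have $L\le\Lambda f\le f$, by the convexity of $L$ and by using constant segments.

Both operations are 1-Lipschitz. Hence the decreasing limit $\Lambda^\infty f=\lim_n\Lambda^nf$ is also a 1-Lipschitz self-map of $\mathcal K$. Passing to the limit in the definition of $\Lambda$ shows that $\Lambda^\infty f$ is convex along every segment.

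The fixed point theorem now gives $f\in\mathcal K$ with
$$f=\Lambda^\infty(f^*).$$
In particular, $f$ is convex along segments and $f\le f^*$.

**Step 2: $f=f^*$.** Put $g_n=\Lambda^n(f^*)$, so that $g_n\ge f$. We claim that for all $n,n'\ge0$, $t\in[0,1]$ and $w,w'\in X$,
$$d(w,w')\le g_n(t,w)+g_{n'}(t,w').\tag{4.1}$$
If $n=0$ or $n'=0$, this follows from the definition of $f^*$. We proceed by induction on $n+n'$, assuming $n,n'\ge1$.

Take segments $c=(\alpha,\eta\circ\beta)$ and $c'=(\alpha',\eta'\circ\beta')$ with $c(r_0)=(t,w)$ and $c'(r_0')=(t,w')$. Put
$$A(r)=(1-r)g_{n-1}(c(0))+r\,g_{n-1}(c(1)),$$
and define $A'$ in the same way from $c'$ and $g_{n'-1}$. Then $A(r)\ge g_n(c(r))$ for all $r$, and $A(r)=g_{n-1}(c(r))$ for $r\in\{0,1\}$. The analogous statements hold for $A'$. By compatibility, the function
$$\Psi(r,r')=d\big(\eta(\beta(r)),\eta'(\beta'(r'))\big)-A(r)-A'(r')$$
is convex on $[0,1]^2$.

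The affine equation $\alpha(r)=\alpha'(r')$ holds along some line through $(r_0,r_0')$. This line meets the square in a closed interval, possibly a single point, whose endpoints lie on the boundary.

At each endpoint, $c(r)$ and $c'(r')$ have the same first coordinate, and one of $r,r'$ lies in $\{0,1\}$. So $\Psi\le0$ there, by (4.1) for $(n-1,n')$ or for $(n,n'-1)$. Convexity gives $\Psi(r_0,r_0')\le0$, that is,
$$d(w,w')\le A(r_0)+A'(r_0').$$
Taking infima over $(c,r_0)$ and $(c',r_0')$ proves (4.1).

Letting $n,n'\to\infty$ gives $d(w,w')\le f(t,w)+f(t,w')$. Thus $f^*\le f$, and so $f=f^*$. Taking $w=w'$ also shows that $f\ge0$.

**Step 3: the geodesic.** By hyperconvexity, for each $t$ there is a point $\gamma(t)$ with $d(\gamma(t),w)\le f(t,w)$ for all $w$. Conversely,
$$f(t,w)=f^*(t,w)\le\sup_{w'}\big(d(w,w')-d(\gamma(t),w')\big)\le d(\gamma(t),w).$$
Hence $f(t,w)=d(\gamma(t),w)$.

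The bound $f\le U$ gives $\gamma(0)=x$ and $d(\gamma(s),y)\le(1-s)D$. In particular $\gamma(1)=y$. For $s<t$, convexity of $f(\cdot,\gamma(s))$ gives
$$d(\gamma(t),\gamma(s))\le\frac{t-s}{1-s}\,d(y,\gamma(s))\le(t-s)D.$$
So $\gamma$ is a geodesic from $x$ to $y$. Convexity of $f$ along segments says precisely that $\gamma$ is compatible with every member of $\mathcal F$. ∎

## 5. Proof of Theorem 3

### 5.1. A space of binary trees

We start from a space generated by formal midpoints of two points. Formal midpoints were also used in [BKS], for a different purpose. Our metric is a variant of the adapted Wasserstein distance between martingales.

A *tree* is either a leaf $0$ or $1$, or a formal pair $[p,q]$ of trees. All trees are finite. A *split* of a tree $x$ is an ordered pair $(x_+,x_-)$ of one of the following forms:

- the *trivial* split $(x,x)$;
- the pair $(p,q)$ or $(q,p)$, if $x=[p,q]$.

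For leaves put $d(x,y)=|x-y|$. For all other pairs define recursively
$$d(x,y)=\min\ \tfrac12\big(d(x_+,y_+)+d(x_-,y_-)\big),$$
where the minimum is over splits of $x$ and $y$ that are not both trivial. Then $d$ is symmetric, $0\le d\le1$, and $d(x,x)=0$. For all splits,
$$d(x,y)\le\tfrac12\sum_\pm d(x_\pm,y_\pm).\tag{5.1}$$

We prove $d(x,z)\le d(x,y)+d(y,z)$ by induction on the total size of the three trees. Suppose first that the minimum defining $d(x,y)$ is attained with the trivial split of $y$. The split of $x$ is then nontrivial, so
$$d(x,z)\le\tfrac12\sum_\pm d(x_\pm,z)\le\tfrac12\sum_\pm d(x_\pm,y)+d(y,z)=d(x,y)+d(y,z).$$
The same argument applies if $d(y,z)$ is attained with the trivial split of $y$.

In the remaining case, either all three trees are leaves and the claim is clear, or both minima use a nontrivial split of $y$. After exchanging signs we may assume that they use the same split. Then
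$$d(x,z)\le\tfrac12\sum_\pm d(x_\pm,z_\pm)\le\tfrac12\sum_\pm\big(d(x_\pm,y_\pm)+d(y_\pm,z_\pm)\big)=d(x,y)+d(y,z).$$

Let $Z_1$ be the completion of the resulting metric quotient. It is separable and has diameter $d(0,1)=1$. By (5.1), the bracket satisfies (2.1), and $d([x,x],x)=d([x,y],[y,x])=0$. So the bracket induces a midpoint map $m$ on $Z_1$.

### 5.2. The variance carried by large steps

For $\delta\ge0$, put $\psi_\delta(h)=\max(|h|-\delta,0)$. Define functions $\pi$ and $J_\delta$ on trees by $\pi(0)=0$, $\pi(1)=1$, $J_\delta(0)=J_\delta(1)=0$, and
$$\pi([p,q])=\frac{\pi(p)+\pi(q)}2,\qquad J_\delta([p,q])=\frac{J_\delta(p)+J_\delta(q)}2+\psi_\delta\Big(\frac{\pi(q)-\pi(p)}2\Big)^2.\tag{5.2}$$
By induction, $\pi$ is 1-Lipschitz and
$$0\le J_\delta\le J_0=\pi(1-\pi)\le\tfrac14.$$
Also $J_\delta(x)\to J_0(x)$ as $\delta\to0$, for every tree $x$.

**Lemma 5.1.** *For all trees $x,y$ and all $\delta\ge0$,*
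$$(\pi(x)-\pi(y))^2+\Big(\sqrt{J_\delta(x)}-\sqrt{J_\delta(y)}\Big)^2\le d(x,y).$$
*In particular, $|J_\delta(x)-J_\delta(y)|\le\sqrt{d(x,y)}$.*

*Proof.* The claim is clear for two leaves. Otherwise choose splits attaining $d(x,y)$, and write $\pi(x_\pm)=\pi(x)\pm h$ and $\pi(y_\pm)=\pi(y)\pm k$. Whether or not the split of $x$ is trivial, $\sqrt{J_\delta(x)}$ is the Euclidean norm of
$$\Big(\sqrt{J_\delta(x_+)/2},\ \sqrt{J_\delta(x_-)/2},\ \psi_\delta(h)\Big),$$
and similarly for $y$. Since $\psi_\delta$ is 1-Lipschitz,
$$\Big(\sqrt{J_\delta(x)}-\sqrt{J_\delta(y)}\Big)^2\le\tfrac12\sum_\pm\Big(\sqrt{J_\delta(x_\pm)}-\sqrt{J_\delta(y_\pm)}\Big)^2+(h-k)^2.$$
Moreover,
$$(\pi(x)-\pi(y))^2+(h-k)^2=\tfrac12\sum_\pm(\pi(x_\pm)-\pi(y_\pm))^2.$$
Add these two relations and use induction on the total size. ∎

Thus $\pi$ and $J_\delta$ extend continuously to $Z_1$, and (5.2) holds with $m$ in place of the bracket. The modulus of continuity in Lemma 5.1 is independent of $\delta$. Consequently
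$$J_\delta(z)\longrightarrow\pi(z)(1-\pi(z))\quad\text{as }\delta\to0\tag{5.3}$$
at every point $z$ of the completion $Z_1$.

### 5.3. A version with a convex bicombing

Let $\sigma^n$ be the bicombing on $Z_1$ given by Lemma 3.1 for the one-term sequence $W=(1/n)$. Compare the discrete constructions in [DL] and [Bas]. Each geodesic $u=\sigma^n_{pq}$ satisfies
$$u(j/n)=m\big(u((j-1)/n),\,u((j+1)/n)\big),\qquad 0<j<n.$$
By (2.1), the distance between two such geodesics is a convex sequence on the grid $\frac1n\mathbb Z\cap[0,1]$. Hence the limit $\sigma$ of $(\sigma^n)$ is a reversible convex bicombing on $Z_1^\omega$.

By (5.2), $\pi\circ u$ is affine on the grid. Also, $J_{\delta/n}\circ u$ exceeds the average of its two neighbouring values by $\psi_\delta(\pi(q)-\pi(p))^2/n^2$. Solving this difference equation gives, at grid points $t$,
$$J_{\delta/n}(u(t))=(1-t)J_{\delta/n}(p)+tJ_{\delta/n}(q)+t(1-t)\,\psi_\delta(\pi(q)-\pi(p))^2.$$

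For $z=(z_n)\in Z_1^\omega$, put
$$\tilde\pi(z)=\lim_\omega\pi(z_n),\qquad \tilde J_\delta(z)=\lim_\omega J_{\delta/n}(z_n).$$
By Lemma 5.1 these are well defined, and $|\tilde J_\delta(z)-\tilde J_\delta(z')|\le\sqrt{d(z,z')}$. Also $\tilde\pi$ is 1-Lipschitz and $\tilde J_0=\tilde\pi(1-\tilde\pi)$. Approximating $t$ by grid points shows that $\tilde\pi$ is affine along $\sigma$-geodesics, and that
$$\tilde J_\delta(\sigma_{pq}(t))=(1-t)\tilde J_\delta(p)+t\tilde J_\delta(q)+t(1-t)\,\psi_\delta(\tilde\pi(q)-\tilde\pi(p))^2.\tag{5.4}$$

Let $Z_2$ be the smallest closed subset of $Z_1^\omega$ that contains $0$ and $1$ and is closed under taking $\sigma$-geodesics. It is complete and has diameter $1$. It is separable, since iterating $\sigma$ at rational times produces a countable dense subset.

The set of points at which $\tilde J_\delta\to\tilde J_0$ contains $0$ and $1$. It is closed by equicontinuity, and it is closed under $\sigma$ by (5.4). It therefore contains $Z_2$. We now drop the tildes, so that (5.3) holds on $Z_2$ as well.

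### 5.4. The common obstruction

Call a subset of $Z_1$ *convex* if it is closed under $m$. Call a subset of $Z_2$ *convex* if it is closed under $\sigma$. In either space, let $H(p,q)$ be the smallest closed convex set containing $p$ and $q$.

**Lemma 5.2.** *Neither $Z_1$ nor $Z_2$ contains a geodesic $\gamma$ from $0$ to $1$ such that*
$$\gamma([s,t])\subset H(\gamma(s),\gamma(t))\qquad\text{for all }s<t.$$

*Proof.* Suppose that $\gamma$ is such a geodesic. Since $\pi$ is 1-Lipschitz, $\pi(\gamma(t))=t$.

Fix $\delta>0$, and take $s,t$ with $0<t-s\le\delta$. Let $A$ be the affine function agreeing with $J_\delta\circ\gamma$ at $s$ and $t$. The set
$$\{z:\ s\le\pi(z)\le t,\ \ J_\delta(z)=A(\pi(z))\}$$
is closed and contains $\gamma(s)$ and $\gamma(t)$. It is convex, because the $\psi_\delta$ term in (5.2) or (5.4) vanishes for any two of its points. Hence it contains $\gamma([s,t])$.

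Thus $J_\delta\circ\gamma$ is affine on every interval of length at most $\delta$, and hence on $[0,1]$. It vanishes at both ends, so $J_\delta(\gamma(\frac12))=0$ for all $\delta>0$. But (5.3) says that these values tend to $\frac14$. ∎

It remains to enlarge the two spaces so that a better bicombing would produce such a geodesic. We need two observations, valid in either space.

First, the distance to a nonempty convex set $C$ satisfies the convexity inequality. In $Z_1$ this means
$$d(m(p,q),C)\le\tfrac12d(p,C)+\tfrac12d(q,C),$$
and in $Z_2$ it means
$$d(\sigma_{pq}(t),C)\le(1-t)\,d(p,C)+t\,d(q,C).$$
These follow from (2.1) and from the conical inequality, respectively.

Second, closed neighbourhoods of convex sets are therefore convex. So the Hausdorff distance satisfies
$$d_{\mathrm{Haus}}\big(H(p,q),H(p',q')\big)\le\max\{d(p,p'),d(q,q')\}.\tag{5.5}$$

In each space, enumerate as $C_1,C_2,\dots$ the sets $H(p,q)$ with $p,q$ in a fixed countable dense subset. Put $\phi_i=d(\cdot,C_i)$, so that $0\le\phi_i\le1$.

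### 5.5. The space $X_1$

Let $\mathcal C$ be the set of 1-Lipschitz functions $g\colon Z_1\to\mathbb R$ satisfying $g(m(a,b))\le\frac12(g(a)+g(b))$ for all $a,b$. It is complete in the supremum metric. The map $z\mapsto d_z=d(z,\cdot)$ embeds $Z_1$ isometrically in $\mathcal C$.

For $g,h\in\mathcal C$, call $k\in\mathcal C$ *admissible* for $(g,h)$ if
$$k(m(a,b))\le\tfrac12\big(g(a)+h(b)\big)\qquad\text{for all }a,b\in Z_1.$$
Sufficiently negative constants are admissible, and every admissible function is at most $(g+h)/2$. Let $M(g,h)$ be the pointwise supremum of all admissible functions. It is itself admissible.

The map $M$ is symmetric, and $M(g,g)=g$. If $k$ is admissible for $(g,h)$, then
$$k-\tfrac12\|g-g'\|_\infty-\tfrac12\|h-h'\|_\infty$$
is admissible for $(g',h')$. Hence $M$ is a midpoint map.

It extends $m$. Indeed, $d_{m(x,y)}$ is admissible for $(d_x,d_y)$ by (2.1). Any other admissible $k$ satisfies $k(m(x,y))\le0$, and so $k\le d_{m(x,y)}$. We may thus regard $Z_1$ as a closed subset of $\mathcal C$ that is closed under $M$.

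Put $w_i=1+\phi_i\in\mathcal C$. Since $w_i\ge1\ge d_z$ and $w_i$ is 1-Lipschitz,
$$\|w_i-d_z\|_\infty=1+\phi_i(z)\qquad\text{for all }z\in Z_1.\tag{5.6}$$
In particular, $d(w_i,Z_1)=1$.

Give $\mathcal C\times[0,1]$ the sum metric and the product midpoint map. Let $X_1$ be its smallest closed subset that is closed under midpoints and contains $Z_1\times\{0\}$ and all the points $(w_i,1)$. Then $X_1$ is separable and complete. By Lemma 3.1 it has a reversible conical bicombing.

The set $\{(g,\lambda):d(g,Z_1)\le\lambda\}$ is closed, is closed under midpoints, and contains these generators. So it contains $X_1$. Therefore $X_1$ is bounded, and its slice $\lambda=0$ is exactly $Z_1\times\{0\}$.

Suppose that $X_1$ has a convex bicombing. In a sum metric, a geodesic whose endpoints have the same second coordinate keeps that coordinate constant. So the chosen geodesic from $(0,0)$ to $(1,0)$ has the form $(\gamma(t),0)$, with $\gamma$ a geodesic in $Z_1$.

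Compare it with the constant geodesic at $(w_i,1)$. By (5.6), $\phi_i\circ\gamma$ is convex for every $i$. By (5.5), $d(\gamma(\cdot),H(p,q))$ is then convex for all $p,q\in Z_1$. Taking $p=\gamma(s)$ and $q=\gamma(t)$ gives $\gamma([s,t])\subset H(\gamma(s),\gamma(t))$. This contradicts Lemma 5.2 and proves part 1.

### 5.6. The space $X_2$

Give $Z_2\times\ell_1$ the sum metric. The product of $\sigma$ with the linear bicombing is reversible and convex. Define
$$X_2=\big\{(z,\lambda)\in Z_2\times\ell_1:\ \|\lambda\|_1\le1,\ \ \phi_i(z)+\lambda_i\le1\text{ for all }i\big\}.$$
This set is bounded, separable and closed. By the first observation in §5.4, the product bicombing restricts to it. Its slice $\lambda=0$ is $Z_2$, and its slice at the $i$-th unit vector $e_i$ is $C_i$.

Let $\tau$ be any conical bicombing on $X_2$. As before, a geodesic with both endpoints in one slice stays in that slice. So $\tau$ restricts to a conical bicombing on $Z_2=Z_2\times\{0\}$.

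Let $p,q\in C_i$. The $\tau$-geodesic from $(p,e_i)$ to $(q,e_i)$ has the form $(c(t),e_i)$ with $c(t)\in C_i$. Comparing it with the geodesic from $(p,0)$ to $(q,0)$, the conical inequality gives
$$d(\tau_{pq}(t),c(t))+1\le1.$$
Thus $\tau_{pq}$ lies in $C_i$. By density, the conical inequality and (5.5), $\tau_{pq}$ lies in $H(p,q)$ for all $p,q\in Z_2$.

If $\tau$ were consistent, the geodesic $\gamma=\tau_{01}$ would therefore contradict Lemma 5.2. This proves part 2 and completes the proof of Theorem 3. ∎
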